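\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbT}{\mathbb T}
\newcommand{\bbF}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\sK}{\mathsf K}
\newcommand{\sA}{\mathsf A}
\newcommand{\sN}{\mathsf N}
\newcommand{\sM}{\mathsf M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Mat}{\operatorname{M}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\setdef}[2]{\left\{ #1 \ :\ #2\right\}}

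\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Optimal Diophantine exponents on the torus]{Optimal Diophantine exponents for groups of toral automorphisms in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the generic exponent in the shrinking target problem for every subgroup $\Gamma$ of $\SL_d(\bbZ)$ that acts irreducibly on $\bbQ^d$. It equals the growth exponent of $\Gamma$ divided by $d$, which is the pigeonhole bound. We deduce this from a cutoff theorem: from almost every starting point, a random walk by toral automorphisms equidistributes down to the finest exponential scale that its entropy allows. Operator norm estimates cannot give these results in general when $d\ge3$. The proof uses translations by torsion points and a lower bound for Furstenberg entropy on flag varieties.
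\end{abstract}

\maketitle

\section{Introduction and Statement of Main Results}

Let $d\ge 2$ and let $\Gamma<\SL_d(\bbZ)$ act on $\bbT^d=\bbR^d/\bbZ^d$. Given $x,y\in\bbT^d$, we ask for which $\alpha>0$ the inequality
\[
\|gx-y\|<\|g\|^{-\alpha}
\]
has infinitely many solutions $g\in\Gamma$. Distances on the torus are Euclidean, and $\|g\|$ is the operator norm. Put
\[
B_R=\setdef{g\in\Gamma}{\|g\|\le e^R},\qquad \delta_\Gamma=\limsup_{R\to\infty}\frac1R\log\#B_R .
\]
A volume count shows that $\alpha$ cannot exceed $\delta_\Gamma/d$ for typical $x,y$. Finkelshtein \cite{F} proved that this bound is attained by all non-elementary subgroups of $\SL_2(\bbZ)$. (For $d=2$ our $\delta_\Gamma$ is twice the critical exponent used there.) We prove that it is attained in all dimensions.

\subsection{Approximation by Lebesgue a.e. points on the $d$-torus}\hfill\par
Call $\Gamma$ \emph{isotypic} if $\bbQ^d$ is a direct sum of isomorphic irreducible $\Gamma$-modules. The main case is that of a group acting irreducibly on $\bbQ^d$, for example a Zariski dense subgroup of $\SL_d(\bbZ)$.

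\begin{mthm}\label{thmA}
Let $\Gamma<\SL_d(\bbZ)$ be isotypic. For Lebesgue a.e. $(x,y)\in\bbT^d\times\bbT^d$, the set
\[
\setdef{g\in\Gamma}{\|gx-y\|<\|g\|^{-\alpha}}
\]
is finite if $\alpha>\delta_\Gamma/d$ and infinite if $0<\alpha<\delta_\Gamma/d$. Moreover, for a.e. $(x,y)$,
\begin{equation}\label{uniform}
\min_{g\in B_R}\|gx-y\|=e^{-(\delta_\Gamma/d+o(1))R}\qquad\text{as }R\to\infty .
\end{equation}
\end{mthm}

The group may be thin or infinitely generated, and it need not be strongly irreducible or contain a proximal element. For $\Gamma=\SL_d(\bbZ)$ one has $\delta_\Gamma=d^2-d$ by \cite{DRS}, so the exponent is $d-1$.

The diagonal action of an isotypic group on $(\bbQ^d)^k$ is isotypic. Hence the theorem also gives the generic exponent for simultaneous approximation, a problem raised in \cite[\S5]{F}.

\begin{cor}
Let $\Gamma<\SL_d(\bbZ)$ be isotypic and $k\ge1$. For a.e. $(x_1,y_1,\dots,x_k,y_k)\in(\bbT^d)^{2k}$,
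\[
\min_{g\in B_R}\ \max_{i\le k}\|gx_i-y_i\|=e^{-(\delta_\Gamma/(kd)+o(1))R}.
\]
\end{cor}

\begin{remark}
The case $\Gamma=\SL_2(\bbZ)$ is due to Ghosh, Gorodnik and Nevo \cite{GGN}. Their method gives optimal exponents for many lattice actions, provided that a certain unitary representation is tempered. Temperedness also underlies the result of \cite{F} for $d=2$, and it is the condition for optimality in the work of Judge and Southerland \cite{JS} on translation surfaces. For $d\ge3$, and for strongly irreducible groups with a proximal element, \cite{F} gives an unspecified positive exponent.

Jana and Kamber \cite{JK} and Assing and Jana \cite{AJ} went beyond the tempered case for the action of $\SL_n(\bbZ[1/p])$ on the symmetric space of $\SL_n(\bbR)$. They rely on density estimates for automorphic forms, which are not available for thin groups. In our problem the operator norm method can never give an exponent larger than $1$ (see \S\ref{sharp}), and we have not found Theorem~\ref{thmA} in the literature even for $\SL_3(\bbZ)$.
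\end{remark}

\begin{remark}
For $d=2$ the result of \cite{F} holds for every target $y$. In higher dimensions that statement is false, already for $\Sp_4(\bbZ)$; see \S\ref{sharp}.
\end{remark}

\subsection{Equidistribution at the optimal scale}\hfill\par
Let $\mu$ be a finitely supported probability measure on $\SL_d(\bbZ)$. We call $\mu$ isotypic if the group generated by its support is. Its \emph{asymptotic entropy} is
\[
h(\mu)=\lim_{n\to\infty}\tfrac1nH(\mu^{*n}),
\]
where $H$ is Shannon entropy. Divide the torus into $N^d$ cubes of side $1/N$, and let $[y]_N=\lfloor Ny\rfloor\in(\bbZ/N\bbZ)^d$ be the label of the cube containing $y$. For $g$ with law $\mu^{*n}$, let $\TV_N(n,x)$ be the total variation distance between the law of $[gx]_N$ and the uniform distribution.

\begin{mthm}\label{thmB}
Let $\mu$ be isotypic with $h=h(\mu)>0$, and let $0<\epsilon<h/d$. As $n\to\infty$,
\begin{enumerate}
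\item for a.e. $x$, $\TV_N(n,x)\to0$ uniformly in $N\le e^{(h/d-\epsilon)n}$;
\item for every $x$, $\TV_N(n,x)\to1$ uniformly in $N\ge e^{(h/d+\epsilon)n}$.
\end{enumerate}
\end{mthm}

Thus the walk, observed at scale $1/N$, has a cutoff at time $d\log N/h$.

\begin{remark}
Bourgain, Furman, Lindenstrauss and Mozes \cite{BFLM} and He and de Saxc\'e \cite{HS} proved exponentially fast equidistribution for strongly irreducible walks. Their results apply to every Diophantine starting point but do not identify the scale. Theorem~\ref{thmB} identifies it, but only for almost every starting point.
\end{remark}

\subsection{Entropy estimates}\hfill\par
Both theorems follow from an entropy formula. Let $\sigma$ be a finitely supported probability measure on $\SL_d(\bbZ)$. For independent $g\sim\sigma$ and uniform $x\in\bbT^d$, put
\[
F_\sigma(N)=H\big([gx]_N\mid x\big).
\]
Clearly $F_\sigma(N)\le\min(H(\sigma),d\log N)$.

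\begin{mthm}\label{thmC}
If $\mu$ is isotypic, then for every $s>0$
\[
\lim_{n\to\infty}\tfrac1nF_{\mu^{*n}}\big(\lfloor e^{sn}\rfloor\big)=\min\big(h(\mu),ds\big).
\]
\end{mthm}

Here is the idea of the proof. Regard $F$ as a function of $n$ and $t=\log N$. Sample several matrices that send $x$ into the same cube, and let $v$ be the dimension of the sum of the images of their differences. We prove discrete versions of the inequalities
\[
\partial_tF\ge v,\qquad \partial_nF\ge\frac{d-v}{d}\,h(\mu).
\]
We never compute $v$. It cancels along the line $t=h(\mu)n/d$, so $F$ grows along that line at the full rate $h(\mu)$.

The first inequality does not use the group structure. It comes from translating $x$ by torsion points, a device that goes back to Host \cite{Ho}. Good scales are found by an averaging over primes which resembles Tao's entropy decrement argument \cite{T}. The use of symmetry to force a sharp threshold for an entropy derivative was suggested by \cite{KK}.

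The second inequality rests on a statement about stationary measures, which we give here in its simplest case.

\begin{mthm}\label{thmD}
Suppose that the group generated by $\supp\mu$ acts irreducibly on $\bbC^d$. Then every $\mu$-stationary probability measure on the variety of flags $U_1\subset\dots\subset U_j$ in $\bbR^d$, $\dim U_i=i$, has Furstenberg entropy at least $\frac jd\,h(\mu)$.
\end{mthm}

For full flags this goes back to Ledrappier \cite{L}. For partial flags we use an entropy inequality of multilinear Kakeya type, in the spirit of Guth \cite{Gu} and Zhang \cite{Z}. We derive it by concentrating the volume of a K\"ahler metric with Yau's theorem, a technique taken from Demailly \cite{D}.

\subsection{Organization of the paper}\hfill\par
\S\ref{background} collects notation and known results. Theorem~\ref{thmD} is proved in \S\ref{flags} and Theorem~\ref{thmC} in \S\ref{torus}. Theorems~\ref{thmB} and~\ref{thmA} follow in \S\ref{approx}, and \S\ref{sharp} discusses their limits.

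\section{Background and Notation}\label{background}

Logarithms are natural. Constants $c,C$ and implied constants may depend on $d$, $\Gamma$ and $\mu$, and further dependence is indicated. Note that $\|g^{-1}\|\le\|g\|^{d-1}$ on $\SL_d(\bbR)$.

\subsection{Entropy}\hfill\par
We write $I(\,\cdot\,;\cdot\,)$ for mutual information and $\KL(\,\cdot\,\|\,\cdot\,)$ for relative entropy. Probability vectors $\theta,\theta'$ on a finite set $S$ satisfy the standard inequalities
\begin{gather}
\tfrac14\|\theta-\theta'\|_1^2\le\|\sqrt\theta-\sqrt{\theta'}\|_2^2\le\KL(\theta\|\theta'),\label{hell}\\
|H(\theta)-H(\theta')|\le\|\theta-\theta'\|_1\log\#S+\log2.\label{fano}
\end{gather}
For an $S$-valued random variable $\gamma$ and $w:S\to(0,\infty)$, Gibbs' inequality reads
\begin{equation}\label{gibbs}
H(\gamma)\le-\E\log w(\gamma)+\log\sum\nolimits_{s\in S}w(s).
\end{equation}

Let the group generated by $\supp\mu$ act continuously on a compact metrizable space. For a probability measure $\nu$ on this space and independent $\gamma\sim\mu$, $\xi\sim\nu$, put
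\[
J(\nu)=I(\gamma;\gamma\xi)=\sum\nolimits_g\mu(g)\KL(g\nu\,\|\,\mu*\nu).
\]
When $\nu$ is stationary, this is its \emph{Furstenberg entropy}. The function $J$ is convex and weak-$*$ lower semicontinuous, because $\KL$ has these properties jointly in its arguments.

Let $\gamma_1,\gamma_2,\dots$ be independent with law $\mu$, and put $\xi_i=\gamma_i\cdots\gamma_1\xi$. The chain rule gives
\begin{equation}\label{chain}
I(\gamma_n\cdots\gamma_1;\xi_n)=\sum_{i=1}^nI(\gamma_i;\xi_n\mid\gamma_{i+1},\dots,\gamma_n)=\sum_{i=0}^{n-1}J(\mu^{*i}*\nu).
\end{equation}

We need two elementary properties of $F$. Counting the cubes of one partition that meet a cube of another gives
\begin{equation}\label{lipN}
-O(1)\le F_\sigma(N')-F_\sigma(N)\le d\log(N'/N)+O(1)\qquad(N\le N').
\end{equation}
Next, let $g\sim\sigma$, $\gamma\sim\tau$ and $x$ be independent. Given $\gamma$, the point $\gamma x$ is uniform, so $H([g\gamma x]_N\mid x,\gamma)=F_\sigma(N)$. Therefore
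\begin{equation}\label{lipn}
F_{\sigma*\tau}(N)-F_\sigma(N)=I\big(\gamma;\,x,[g\gamma x]_N\big)\in[0,H(\tau)].
\end{equation}

\subsection{Reductive groups}\label{reductive}\hfill\par
Let $\Gamma$ be isotypic and let $G$ be its Zariski closure in $\SL_d(\bbR)$. Then $G$ is reductive, so by \cite{M} it is self-adjoint for some inner product on $\bbR^d$. We use this inner product whenever we work with $G$. This changes norms by bounded factors only.

Let $\sK$ be the group of orthogonal elements of $G$, and let ${}^\circ$ denote identity components in the usual topology. We have the Iwasawa and Cartan decompositions
\[
G=\sK\sA\sN=\sK\sA^+\sK^\circ .
\]
Here $\sA$ consists of positive self-adjoint matrices, $\sN$ is unipotent, and $\sA^+$ is the closed Weyl chamber on which the roots of $\sN$ are nonnegative. Let $\bar\sN$ be the opposite unipotent group and $\sM$ the centralizer of $\sA$ in $\sK^\circ$. The product map identifies $\bar\sN\times\sM\times\sA\sN$ with an open subset of $G^\circ$, the \emph{big cell}. Its complement in $G^\circ$ is the zero set of a polynomial.

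\begin{theorem}[Benoist--Quint]\label{BQ}
Let $\mu$ be a probability measure whose support is finite and generates $\Gamma$.
\begin{enumerate}
\item For every real algebraic representation $V$ of $G$, each ergodic $\mu$-stationary probability measure on $\mathbf P(V)$ is carried by a compact $G$-orbit.
\item Let $k\in\sK$, let $\gamma_i$ be independent with law $\mu$, and let $\gamma_n\cdots\gamma_1k=k_na_nu_n$ be the Iwasawa decomposition. Then $\frac1n\log a_n$ converges almost surely to a point of $\log\sA^+$.
\end{enumerate}
\end{theorem}

Part (1) is proved in \cite{BQ1}; see also \cite[Corollary 1.2]{AS}. Part (2) is the law of large numbers \cite[Theorem 10.9]{BQ2}. For disconnected $G$ it also follows from the connected case, by conjugating by $k$ and passing to the return times to the Zariski identity component.

\subsection{Spectral gap}\hfill\par
Put $Pf(x)=\sum_g\mu(g)f(gx)$. We need a spectral gap for $P$, but its size will not matter.

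\begin{lemma}\label{gap}
If $\mu$ is isotypic and $h(\mu)>0$, then $\|P^m\|\le Ce^{-c_0m}$ on $L^2_0(\bbT^d)$ for some $c_0>0$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be generated by $\supp\mu$. If the spectral radius of $P$ is $1$, there are $\lambda$ with $|\lambda|=1$ and unit vectors $f_i\in L^2_0$ with $\|Pf_i-\lambda f_i\|\to0$. Then $\|f_i\circ g-\lambda f_i\|\to0$ for $g\in\supp\mu$, so the $f_i$ are almost invariant under $\Gamma'=[\Gamma,\Gamma]$.

Bekka and Guivarc'h \cite[Theorem 1]{BG} showed that a group with almost invariant vectors in $L_0^2(\bbT^d)$ acts on some nonzero quotient of $\bbQ^d$ through a virtually abelian group. By Clifford's theorem, $\bbQ^d$ is a direct sum of irreducible $\Gamma'$-modules that are conjugate under $\Gamma$. Hence $\Gamma'$ is virtually abelian, and $\Gamma$ is virtually solvable. Its Zariski closure is reductive, so $\Gamma$ is virtually abelian. This forces $h(\mu)=0$.
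\end{proof}

\section{The Entropy Estimate for Flags}\label{flags}

In this section $\mu$ is isotypic, $\Gamma$ is generated by its support, and $h=h(\mu)$. Let $\cC$ be the commutant of $\Gamma$ in $\Mat_d(\bbQ)$. Call a subspace $U\subset\bbR^d$ \emph{balanced} if it is $\cC$-invariant and
\[
\tr(c|_U)=\frac{\dim U}{d}\tr(c)\qquad\text{for all }c\in\cC .
\]
This condition is closed and $\Gamma$-invariant. Since $\Gamma$ is isotypic, $\cC$ is a simple algebra and has only one simple module. So \emph{every rational $\cC$-invariant subspace is balanced}.

For $1\le j\le d$, let $X_j$ be the compact space of flags $\xi=(U_1\subset\dots\subset U_j)$ in $\bbR^d$ with $\dim U_i=i$ and with $U_\xi:=U_j$ balanced. If $\Gamma$ is irreducible on $\bbC^d$, then $\cC=\bbQ$ and every subspace is balanced. The following therefore contains Theorem~\ref{thmD}.

\begin{theorem}\label{flagthm}
Every $\mu$-stationary probability measure $\nu$ on $X_j$ satisfies $J(\nu)\ge jh/d$.
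\end{theorem}

\subsection{From flags to random matrices}\hfill\par
We first derive the consequence that will be used on the torus.

\begin{cor}\label{frames}
There are numbers $\epsilon_L\to0$, depending only on $\mu$, with the following property. If $\gamma\sim\mu^{*L}$, and $\Phi$ is an independent random matrix taking finitely many values in $\Mat_d(\bbQ)$, then
\[
I(\gamma;\Phi\gamma)\ge L\Big(\frac hd\,\E\rank\Phi-\epsilon_L\Big).
\]
\end{cor}

\begin{proof}
Transposition preserves isotypicity and asymptotic entropy, so it is enough to bound $I(\gamma;\gamma\Phi)$.

Let $\nu_L$ be any sequence of probability measures on $X_j$, and put $\bar\nu_L=\frac1L\sum_{i<L}\mu^{*i}*\nu_L$. For $\xi\sim\nu_L$ independent of $\gamma$, \eqref{chain} and convexity give $I(\gamma;\gamma\xi)\ge LJ(\bar\nu_L)$. Every limit point of $(\bar\nu_L)$ is stationary, so $\liminf J(\bar\nu_L)\ge jh/d$ by Theorem~\ref{flagthm} and semicontinuity. The sequence was arbitrary. Hence
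\[
I(\gamma;\gamma\xi)\ge L(jh/d-\epsilon_L)
\]
uniformly in the law of $\xi$, with $\epsilon_L\to0$.

Fix a basis $c_1,\dots,c_m$ of $\cC$ and list the columns of $c_1\Phi,\dots,c_m\Phi$ in order. For $\Phi\ne0$, the distinct nonzero spans of initial segments of this list form a flag $\xi(\Phi)$. Its last member is rational and $\cC$-invariant. So $\xi(\Phi)\in X_j$ for some $j=j(\Phi)\ge\rank\Phi$. Put $j(0)=0$. Since $\xi(\gamma\Phi)=\gamma\xi(\Phi)$, the number $j(\Phi)$ is determined by $\gamma\Phi$. It is also independent of $\gamma$. Condition on it and apply the displayed inequality.
\end{proof}

\subsection{Three geometric lemmas}\hfill\par
Fix a stationary measure $\nu$ on $X_j$. A flag $\xi$ determines, up to signs, an orthonormal basis of $U_\xi$ whose first $i$ vectors span $U_i$. In these bases, $g:U_\xi\to U_{g\xi}$ has a triangular matrix
\[
R=DR',
\]
where $D=D(g,\xi)$ is positive diagonal and $R'$ has diagonal entries $\pm1$. Put $\kappa(g,\xi)=\log\|R'^{-1}\|\ge0$. Neither $D$ nor $\kappa$ depends on the signs, and both $\|\log D\|$ and $\kappa$ are $O(1+\log\|g\|)$.

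The first lemma says that the flag $g\xi$ essentially gives the axes of the image of the unit ball of $U_\xi$.

\begin{lemma}\label{axes}
For independent $\gamma\sim\mu^{*n}$ and $\xi\sim\nu$, we have $\E\,\kappa(\gamma,\xi)=o(n)$.
\end{lemma}

\begin{proof}
Embed the flag variety in $\mathbf P(\bigotimes_{i\le j}\bigwedge^i\bbR^d)$. By Theorem~\ref{BQ}(1) and ergodic decomposition, $\nu$-a.e. $\xi$ has a compact $G$-orbit. The group $\sA\sN$ is connected and triangularizable over $\bbR$, so it fixes a point $\xi_0$ of this orbit. Thus $\xi=k\xi_0$ with $k\in\sK$.

Write $\gamma_n\cdots\gamma_1k=k_na_nu_n$. In the orthonormal basis attached to $\xi_0$, the restriction of $a_n$ to $U_{\xi_0}$ is triangular and self-adjoint, hence diagonal. The restriction of $u_n$ is unitriangular. So these restrictions are $D$ and $R'$, and
\[
\kappa(\gamma_n\cdots\gamma_1,\xi)\le\log\|u_n^{-1}\|.
\]
We have $\gamma_{n+1}k_n=k_{n+1}b_nw_n$ with $b_n\in\sA$ and $w_n\in\sN$ bounded, and so $u_{n+1}=(a_n^{-1}w_na_n)u_n$. By Theorem~\ref{BQ}(2), almost surely $\|a_n^{-1}w_n^{-1}a_n\|\le e^{o(n)}$. A product of $n$ unitriangular matrices of norm at most $K$ has norm $O((nK)^d)$. Hence $\|u_n^{-1}\|\le e^{o(n)}$ almost surely. Bounded convergence, applied to $\kappa/n$, finishes the proof.
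\end{proof}

Give $\Mat_d(\bbC)$ the Hilbert--Schmidt inner product, and put
\[
W_\xi=\setdef{z\in\Mat_d(\bbC)}{zU_\xi=0},\qquad\beta=1-j/d .
\]
Then $\dim W_\xi=\beta d^2$ and $W_{g\xi}=W_\xi g^{-1}$. We identify Hermitian forms on $\Mat_d(\bbC)$ with operators. For a positive definite form $Q$, let $\det_WQ$ be the determinant of its restriction to a subspace $W$, in an orthonormal basis.

The next lemma is an approximate form of the Gaussian criterion for Brascamp--Lieb inequalities \cite{BCCT}. The first half of its proof is the usual Harder--Narasimhan argument.

\begin{lemma}\label{BL}
For every $\eta>0$ there is $C_\eta$, depending also on $\nu$, such that every positive definite $Q$ satisfies
\[
\int\log\det\nolimits_{W_\xi}Q\,d\nu(\xi)\ge\beta\log\det Q-\eta\|\log Q\|-C_\eta .
\]
\end{lemma}

\begin{proof}
For a complex subspace $Z\subset\Mat_d(\bbC)$ let
\[
\chi(Z)=\int\dim(W_\xi\cap Z)\,d\nu(\xi)-\beta\dim Z .
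\]
We claim that $\chi\le0$. The function $\chi$ is upper semicontinuous, so it attains its maximum. It satisfies $\chi(Z+Z')+\chi(Z\cap Z')\ge\chi(Z)+\chi(Z')$, so some maximizer $Z_*$ contains all the others. Stationarity gives $\chi(Z)=\sum_g\mu(g)\chi(Zg)$. Hence $Z_*g=Z_*$ for $g\in\supp\mu$, and $Z_*$ is a right module over the complex span $\mathcal A$ of $\Gamma$.

Write $\bbC^d=\bigoplus_iE_i\otimes\bbC^{m_i}$, where $\mathcal A=\bigoplus_i\End(E_i)$ and $\cC\otimes\bbC=\bigoplus_i\Mat_{m_i}(\bbC)$. As $U_\xi$ is balanced, its complexification is $\bigoplus_iE_i'\otimes\bbC^{m_i}$ with $\dim E_i'=\frac jd\dim E_i$. It is therefore the image of an idempotent $\pi\in\mathcal A$ of relative rank $j/d$ in each factor. Such an idempotent has relative rank $j/d$ on every right $\mathcal A$-module. Its kernel on $Z_*$ is $W_\xi\cap Z_*$. So $\chi(Z_*)=0$, which proves the claim.

For Hermitian $S$ with $\|S\|=1$, put
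\[
b(t,S)=\int\log\det\nolimits_{W_\xi}e^{tS}\,d\nu(\xi)-\beta t\tr S .
\]
By the Cauchy--Binet formula, $\det_We^{tS}$ is a convex combination of exponentials in $t$. So $b(t,S)$ is convex in $t$ and vanishes at $0$, and $b(t,S)/t$ is nondecreasing for $t>0$.

Let $s_1\ge\dots\ge s_{d^2}$ be the eigenvalues of $S$, and let $Z_i$ be spanned by the eigenvectors of index greater than $i$. Putting a basis of $W$ in echelon form shows that the largest exponent occurring in $\det_We^{tS}$ is $\sum_is_i(\dim W\cap Z_{i-1}-\dim W\cap Z_i)$. Since $\chi(Z_0)=\chi(Z_{d^2})=0$, summation by parts gives
\[
\lim_{t\to\infty}\frac{b(t,S)}t=-\sum_{0<i<d^2}(s_i-s_{i+1})\chi(Z_i)\ge0 .
\]
The open sets $\{S:b(t,S)>-\eta t\}$ thus increase with $t$ and cover the unit sphere. By compactness they equal the sphere for all $t$ beyond some $t_\eta$. For $t\le t_\eta$ the function $b$ is bounded. Now write $Q=e^{tS}$.
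\end{proof}

\begin{lemma}\label{yau}
Let $f$ be a smooth, compactly supported probability density on $\Mat_d(\bbC)$. There is a smooth Hermitian metric $z\mapsto Q(z)$ on $\Mat_d(\bbC)$ such that $\det Q\ge cf$, and every complex affine subspace $z+W$ has volume
\[
\int_{z+W}\det\nolimits_WQ\le C .
\]
The constants $c,C>0$ depend only on $d$.
\end{lemma}

\begin{proof}
Regard $\Mat_d(\bbC)$ as an affine chart of $\mathbf P^m(\bbC)$, where $m=d^2$. Let $\omega_0$ be the Fubini--Study form, normalized by $\int\omega_0^m=1$. By Yau's theorem \cite{Y}, every smooth positive volume form of mass $1$ equals $\omega^m$ for some K\"ahler form $\omega$ cohomologous to $\omega_0$. Apply this to $\frac12\omega_0^m+\frac12f\,dz$, and let $Q$ be the metric of $\omega$. The first assertion is then clear. The second holds because $\omega^k$ has integral $1$ over each projective $k$-plane.
\end{proof}

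\subsection{Estimating the Furstenberg entropy}\hfill\par
\begin{proof}[Proof of Theorem~\ref{flagthm}]
Let $\gamma\sim\mu^{*n}$ and $\xi\sim\nu$ be independent. By \eqref{chain},
\[
nJ(\nu)=H(\gamma)-H(\gamma\mid\gamma\xi).
\]
We will bound the last term using \eqref{gibbs}.

Since $\Gamma$ is discrete, there is a ball $\cO\subset\Mat_d(\bbC)$ about the identity whose translates $\cO g$, $g\in\Gamma$, are disjoint. We may assume that $\|z\|\le2$ on $\cO$. Fix a smooth, compactly supported probability density $\phi$ that is bounded away from zero on $\cO$. Right multiplication by $g\in\Gamma$ preserves volume, so Lemma~\ref{yau} applies to $f(z)=\sum_g\mu^{*n}(g)\phi(zg)$. Let $Q$ be the resulting metric, and let $Q_g$ be its pullback under $z\mapsto zg^{-1}$. Define
\[
w(g,\xi)=\int_\cO\det\nolimits_{W_\xi}Q_g(z)\,dz .
\]

\emph{Step 1: a lower bound for $w$.}
Let $g\in\supp\mu^{*n}$. On $\cO$ we have $\det Q_g\ge c\mu^{*n}(g)$. Every complex line has $Q_g$-volume at most $C$, so integration along coordinate lines gives $\int_\cO\tr Q_g=O(1)$. Since
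\[
\|\log Q_g\|\le d^2\log^+\|Q_g\|+\log^+(1/\det Q_g),
\]
the average of $\|\log Q_g\|$ over $\cO$ is at most $-\log\mu^{*n}(g)+O(1)$. Jensen's inequality and Lemma~\ref{BL} now give
\[
\int\log w(g,\xi)\,d\nu(\xi)\ge(\beta+\eta)\log\mu^{*n}(g)-O_{\eta,\nu}(1).
\]
Averaging over $g$, we obtain
\begin{equation}\label{wlow}
-\E\log w(\gamma,\xi)\le(\beta+\eta)H(\gamma)+O_{\eta,\nu}(1).
\end{equation}

\emph{Step 2: an upper bound for sums of $w$.}
Give the pair $(g,\xi)$ the label $(D_0,\kappa_0)$, where $\log D_0$ is obtained by rounding the entries of $\log D(g,\xi)$ down, and $\kappa_0=\lceil\kappa(g,\xi)\rceil$. For $g\in\supp\mu^{*n}$ only $n^{O(1)}$ labels occur. Fix a flag $\psi$ and a label. Let $S$ be the set of $g\in\supp\mu^{*n}$ for which $(g,g^{-1}\psi)$ has this label.

Using the basis of $U_\psi$, regard the restriction $z|_{U_\psi}$ as a complex $d\times j$ matrix. For such a matrix $b$, let $\vol_b$ be the $Q$-volume on the affine subspace $\{z:z|_{U_\psi}=b\}$.

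Let $g\in S$ and $\xi=g^{-1}\psi$, and let $R=DR'$ be the matrix of $g:U_\xi\to U_\psi$. The map $z\mapsto zg^{-1}$ is an isometry from $Q_g$ to $Q$. It takes $\{z:z|_{U_\xi}=bR\}$ onto $\{z:z|_{U_\psi}=b\}$. The map $b\mapsto bR$ has real Jacobian $(\det D)^{2d}$. So Fubini's theorem gives
\[
w(g,g^{-1}\psi)=(\det D)^{2d}\int\vol_b(\cO g^{-1})\,db .
\]
The integrand vanishes unless $\|bR\|\le2$, and this inequality implies $\|bD_0\|\le2e^{\kappa_0}$. The set defined by the last inequality does not depend on $g\in S$, and it has measure $O(e^{2dj\kappa_0}(\det D_0)^{-2d})$. Also $\det D=O(\det D_0)$. Finally, the sets $\cO g^{-1}$ are disjoint, so $\sum_g\vol_b(\cO g^{-1})\le C$ for every $b$. Therefore
\begin{equation}\label{wup}
\sum_{g\in S}w(g,g^{-1}\psi)=O(e^{2dj\kappa_0}).
\end{equation}

\emph{Step 3: conclusion.}
Revealing the label of $(\gamma,\xi)$ costs entropy $O(\log n)$. Apply \eqref{gibbs} conditionally on $\gamma\xi$ and on the label. By \eqref{wup}, \eqref{wlow} and Lemma~\ref{axes},
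\[
H(\gamma\mid\gamma\xi)\le-\E\log w(\gamma,\xi)+O\big(\log n+\E\,\kappa(\gamma,\xi)\big)\le(\beta+\eta)H(\gamma)+o(n).
\]
Hence $nJ(\nu)\ge(j/d-\eta)H(\mu^{*n})-o(n)$. Divide by $n$, and let $n\to\infty$ and then $\eta\to0$.
\end{proof}

\section{The Entropy Estimate for the Torus}\label{torus}

In this section we prove Theorem~\ref{thmC}. A \emph{flat} is a subset of $\Mat_d(\bbQ)$ of the form $g+\Hom(\bbQ^d,V)$, where $V\subset\bbQ^d$ is a subspace, called its \emph{direction}.

Given $\sigma$ and $N$, take independent $g_0\sim\sigma$ and uniform $x\in\bbT^d$. Then draw $g_1,g_2,\dots$ independently from $\sigma$ conditioned on $\{g:[gx]_N=[g_0x]_N\}$. We call $(g_i)_{i\ge0}$ a \emph{$(\sigma,N)$-sample}. Its terms are conditionally i.i.d. given $(x,[g_0x]_N)$, so it is exchangeable. The smallest flat containing $g_0,\dots,g_r$ is
\[
\Lambda_r=g_0+\Hom(\bbQ^d,V_r),\qquad V_r=\sum_{i=1}^r(g_i-g_0)\bbQ^d .
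\]
Put $v_r(\sigma,N)=\E\dim V_r$. This number lies in $[0,d]$ and is nondecreasing in $r$. For $r\le s$, exchangeability gives
\[
\Prob(g_{s+1}\notin\Lambda_s)\le\Prob(g_{r+1}\notin\Lambda_r)\le v_{r+1}-v_r .
\]
Summing over $r=0,\dots,s$, we get
\begin{equation}\label{next}
\Prob(g_{s+1}\notin\Lambda_s)\le d/(s+1).
\end{equation}

Let $\cP_n$ be the set of primes in $[n^2,2n^2]$, so that $\#\cP_n\ge cn^2/\log n$. We write $\E_p,\E_q$ for averages over $\cP_n$, and put
\[
\Delta_\sigma(N;p,q)=F_\sigma(Np)+F_\sigma(Nq)-F_\sigma(Npq)-F_\sigma(N).
\]
The two inequalities described in the introduction are the following.

\begin{prop}\label{scale}
We always have $\Delta_\sigma(N;p,q)\ge0$. Fix $r\ge1$ and $C_0>0$. If $N\le e^{C_0n}$ and $\|g\|\le e^{C_0n}$ on $\supp\sigma$, then
\[
\frac{\E_pF_\sigma(Np)-F_\sigma(N)}{2\log n}\ge v_r(\sigma,N)-O\Big(\sqrt{\E_p\E_q\Delta_\sigma(N;p,q)}\Big)-o(1)
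\]
as $n\to\infty$. The implied constant and the term $o(1)$ depend only on $d,r,C_0$.
\end{prop}

\begin{prop}\label{length}
Let $\mu$ be isotypic, $h=h(\mu)$, $c_\mu=\log\#\supp\mu$, and $\sigma'=\sigma*\mu^{*L}$. For all integers $r,M,N\ge1$,
\begin{multline*}
\frac{F_{\sigma'}(N)-F_\sigma(N)}L\ge\frac hd\big(d-v_r(\sigma,N)\big)-\epsilon_L-\frac{\log2}L\\
-c_\mu\Big(v_{Mr}(\sigma',N)-v_r(\sigma,N)+\frac{2d(d+1)}M\Big),
\end{multline*}
where $\epsilon_L$ is as in Corollary~\ref{frames}.
\end{prop}

\subsection{Reduction to the two inequalities}\hfill\par
\begin{proof}[Propositions~\ref{scale} and~\ref{length} imply Theorem~\ref{thmC}]
We may assume that $h>0$. By \eqref{lipN} and the trivial upper bound for $F$, it suffices to prove
\begin{equation}\label{goal}
F_{\mu^{*n}}\big(\lfloor e^{hn/d}\rfloor\big)\ge hn-o(n).
\end{equation}
Fix a large integer $M$. Below, the terms $o(\cdot)$ refer to $n\to\infty$ with $M$ fixed. Put
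\[
\ell=2\log n,\qquad L=\lceil d\ell/h\rceil,\qquad T=2\lfloor n/L\rfloor .
\]
Let $N_i$ be a product of $i$ independent uniform elements of $\cP_n$. For integers $a,i\ge0$ define
\begin{gather*}
u(a,i)=\E F_{\mu^{*aL}}(N_i),\qquad v_r(a,i)=\E\,v_r(\mu^{*aL},N_i),\\
\Delta(a,i)=2u(a,i+1)-u(a,i+2)-u(a,i).
\end{gather*}
The number $\Delta(a,i)$ is the mean of $\Delta_{\mu^{*aL}}(N_i;p,q)$, so it is nonnegative. Since $u(a,i)$ is nondecreasing in $i$, telescoping gives
\begin{equation}\label{tele}
\sum\nolimits_i\Delta(a,i)\le u(a,1)-u(a,0)=O(\ell).
\end{equation}

For $a,i\le T$ we have $aL\le2n$ and $\log N_i=O(n)$. Also $L\to\infty$ and $L=(1+o(1))d\ell/h$. So for $r\le M^M$ the propositions give, uniformly in $a,i\le T$,
\begin{align*}
\ell^{-1}\big(u(a,i+1)-u(a,i)\big)&\ge v_r(a,i)-O_M\big(\sqrt{\Delta(a,i)}\big)-o(1),\\
\ell^{-1}\big(u(a+1,i)-u(a,i)\big)&\ge d-v_r(a,i)-c'\big(v_{Mr}(a+1,i)-v_r(a,i)\big)\\
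&\qquad-O(1/M)-o(1),
\end{align*}
where $c'=c_\mu d/h$.

Let $(a_t,i_t)$ be the random walk from $(0,0)$ whose steps are $(1,0)$ and $(0,1)$ with probability $\frac12$ each. For a function $\varphi(a,i)$ write
\[
\langle\varphi\rangle=\frac1T\sum_{t<T}\E\,\varphi(a_t,i_t).
\]
Average the two inequalities at $(a_t,i_t)$ and sum over $t<T$. As $u(0,0)=0$, this yields
\begin{multline}\label{sum}
\frac{2\,\E u(a_T,i_T)}{T\ell}\ge d-c'\big\langle v_{Mr}(a+1,i)-v_r(a,i)\big\rangle\\
-O_M\big(\sqrt{\langle\Delta\rangle}\big)-O(1/M)-o(1).
\end{multline}

The walk visits $(a,i)$ with probability $O((a+i+1)^{-1/2})$. By \eqref{tele},
\[
\langle\Delta\rangle=O\Big(\frac\ell T\sum_{a<T}(a+1)^{-1/2}\Big)=O(\ell/\sqrt T)=o(1).
\]
The laws of $(a_t+1,i_t)$ and $(a_{t+1},i_{t+1})$ are at total variation distance $O((t+1)^{-1/2})$. So the first bracket in \eqref{sum} equals $\langle v_{Mr}\rangle-\langle v_r\rangle+o(1)$. Since $0\le\langle v_r\rangle\le d$, for each $n$ we can choose $r\in\{1,M,\dots,M^{M-1}\}$ with $\langle v_{Mr}\rangle-\langle v_r\rangle\le d/M$. As $dT\ell/2=hn+o(n)$, we conclude that
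\[
\E u(a_T,i_T)\ge hn-O(n/M)-o(n).
\]

Finally, $a_T$ and $i_T$ differ from $T/2$ by $O(\sqrt T)$ in mean, and $\log N_i=i\ell+O(i)$. Hence $\E|a_TL-n|=o(n)$ and $\E|\log N_{i_T}-hn/d|=o(n)$. By \eqref{lipN} and \eqref{lipn}, $\E u(a_T,i_T)$ differs from the left side of \eqref{goal} by $o(n)$. Since $M$ was arbitrary, \eqref{goal} follows.
\end{proof}

\subsection{Refining the scale}\hfill\par
\begin{proof}[Proof of Proposition~\ref{scale}]
We drop the subscript $\sigma$ and fix $p$. The reduction of $[y]_{Np}$ modulo $N$ is $[py]_N$. For $g\in\supp\sigma$ and $x\in\bbT^d$ we can therefore define a probability vector on $\bbF_p^d$ by
\[
\theta^N_{g,x}(a)=\frac{\sigma\{g':[g'x]_{Np}=[gx]_{Np}+Na\}}{\sigma\{g':[pg'x]_N=[pgx]_N\}} .
\]
Let $g\sim\sigma$ and uniform $x$ be independent. Since $px$ is also uniform,
\begin{equation}\label{Htheta}
\E H(\theta^N_{g,x})=H\big([gx]_{Np}\mid x,[pgx]_N\big)=F(Np)-F(N).
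\end{equation}

\emph{Step 1: comparing $x$ with $qx$.}
Put $Y(g')=[g'x]_{Npq}$. Then $\theta^{Nq}_{g,x}$ is the law of the element $a\in\bbF_p^d$ defined by $Y(g')=Y(g)+Nqa$, when $g'\sim\sigma$ is conditioned on
\begin{equation}\label{fine}
Y(g')\equiv Y(g)\pmod{Nq}.
\end{equation}
We have $[g'x]_{Np}=\lfloor Y(g')/q\rfloor$ and $[g'qx]_{Np}=Y(g')\bmod Np$. So, under \eqref{fine},
\[
[g'x]_{Np}=[gx]_{Np}+Na,\qquad[g'qx]_{Np}=[gqx]_{Np}+Nqa .
\]

By the first identity, $\theta^{Nq}_{g,x}$ and $\theta^N_{g,x}$ are conditional laws of the same variable $[g'x]_{Np}$. The former is conditioned on $[pg'x]_{Nq}$, and the latter on the coarser datum $[pg'x]_N$. For nested conditionings, the mean relative entropy is the difference of the conditional entropies. So \eqref{Htheta} gives
\[
\E\KL\big(\theta^{Nq}_{g,x}\,\big\|\,\theta^N_{g,x}\big)=\Delta(N;p,q).
\]
In particular $\Delta(N;p,q)\ge0$.

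Now let $q\ne p$, and let $U_q$ be the unitary operator $(U_q\theta)(a)=\theta(qa)$ on $\ell^2(\bbF_p^d)$. By the second identity, $\theta^{Nq}_{g,x}$ and $U_q\theta^N_{g,qx}$ are conditional laws of $[g'qx]_{Np}$, given $Y(g')$ modulo $Nq$ and modulo $N$ respectively. Since $qx$ is uniform, we get in the same way
\[
\E\KL\big(\theta^{Nq}_{g,x}\,\big\|\,U_q\theta^N_{g,qx}\big)=\Delta(N;p,q).
\]
From now on write $\theta_{g,x}=\theta^N_{g,x}$ and $f_g(x)=\sqrt{\theta_{g,x}}\in\ell^2(\bbF_p^d)$. By \eqref{hell},
\begin{equation}\label{timesq}
\E\|f_g(x)-U_qf_g(qx)\|_2^2\le4\Delta(N;p,q)\qquad(q\ne p).
\end{equation}

\emph{Step 2: $\theta_{g,x}$ hardly depends on $x$.}
For $k\in\bbZ^d$ let $m_k=\E\|\hat f_g(k)\|_2^2$, where $\hat f_g(k)$ is the Fourier coefficient of $x\mapsto f_g(x)$. The function $x\mapsto U_qf_g(qx)$ has its frequencies in $q\bbZ^d$. So \eqref{timesq} gives
\[
\sum_{k\notin q\bbZ^d}m_k\le4\Delta(N;p,q)\qquad(q\ne p).
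\]
Let $K=e^{C_1n}$, with $C_1$ chosen below. A nonzero $k$ with $\|k\|_\infty\le K$ is divisible by only $O(n)$ primes. For large $n$, at least half of the primes in $\cP_n$ therefore differ from $p$ and do not divide $k$. Averaging over $q$,
\[
\sum_{0<\|k\|_\infty\le K}m_k\le8\,\E_q\Delta(N;p,q).
\]

To treat the other frequencies, let $z$ be uniform in $[-1/K,1/K]^d$. If $\|k\|_\infty>K$, then $|\E e^{2\pi i\langle k,z\rangle}|\le\frac12$. Hence
\[
\sum_{\|k\|_\infty>K}m_k\le\E\|f_g(x+z)-f_g(x)\|_2^2 .
\]
The unit vectors $f_g(x+z)$ and $f_g(x)$ are equal unless $[g'(x+z)]_{Np}\ne[g'x]_{Np}$ for some $g'\in\supp\sigma$. For a given $g'$ this has probability $O(Np\,e^{C_0n}/K)$, and $\#\supp\sigma\le(3e^{C_0n})^{d^2}$. If $C_1$ is large in terms of $d$ and $C_0$, the last sum is thus at most $e^{-n}$.

Let $b$ be uniform in $\bbF_p^d$ and independent of $(g,x)$. By \eqref{hell} and Parseval's identity,
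\begin{equation}\label{tau}
\tau_p:=\E\|\theta_{g,x+b/p}-\theta_{g,x}\|_1=O\Big(\sqrt{\E_q\Delta(N;p,q)+e^{-n}}\Big).
\end{equation}

\emph{Step 3: $\theta_{g,x}$ is almost invariant under a subspace.}
Take $x$ uniform, and build a $(\sigma,N)$-sample $(g_i)$ from the uniform point $px$. Thus $[pg_ix]_N=[pg_0x]_N$ for all $i$, and each pair $(g_i,x)$ has the law of $(g,x)$. Define $a_i\in\bbF_p^d$ by $[g_ix]_{Np}=[g_0x]_{Np}+Na_i$.

Let $b$ be uniform in $\bbF_p^d$ and independent of all this, and put $x'=x+b/p$. For any integer matrix $g'$ we have $[g'x']_{Np}=[g'x]_{Np}+Ng'b$. The definition of $\theta$ then gives
\[
\theta_{g_i,x}=\theta_{g_0,x}(\,\cdot+a_i),\qquad\theta_{g_i,x'}=\theta_{g_0,x'}\big(\cdot+a_i+(g_i-g_0)b\big).
\]
Applying \eqref{tau} to both $g_0$ and $g_i$, we get
\[
\E\big\|\theta_{g_0,x}\big(\cdot+(g_i-g_0)b\big)-\theta_{g_0,x}\big\|_1\le2\tau_p .
\]

If $b_1,\dots,b_r$ are independent copies of $b$, then $\sum_i(g_i-g_0)b_i$ is uniform on the subspace $V_r^{(p)}=\sum_{i\le r}(g_i-g_0)\bbF_p^d$. Let $\bar\theta$ be the average of the translates of $\theta_{g_0,x}$ by $V_r^{(p)}$. By the triangle inequality, $\E\|\bar\theta-\theta_{g_0,x}\|_1\le2r\tau_p$. Since $\bar\theta$ is invariant under $V_r^{(p)}$, its entropy is at least $\dim V_r^{(p)}\log p$. By \eqref{fano} and \eqref{Htheta},
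\[
F(Np)-F(N)\ge\big(\E\dim V_r^{(p)}-2dr\tau_p\big)\log p-\log2 .
\]

It remains to average over $p$. The law of the sample does not depend on $p$. If $V_r\neq0$, the integer matrix $(g_1-g_0,\dots,g_r-g_0)$ has a nonzero minor of order $\dim V_r$, and this minor has size $e^{O(n)}$. So $\dim V_r^{(p)}=\dim V_r$ for all but $O(n)$ primes, and
\[
\E_p\E\dim V_r^{(p)}=v_r(\sigma,N)-o(1).
\]
The proposition follows from this, \eqref{tau}, Jensen's inequality, and $\log p=2\log n+O(1)$.
\end{proof}

\subsection{Lengthening the walk}\hfill\par
\begin{proof}[Proof of Proposition~\ref{length}]
Let $g_0\sim\sigma$, $\gamma\sim\mu^{*L}$ and uniform $x$ be independent. Put $Y=[g_0\gamma x]_N$ and $s=Mr$. We construct two flats.

Draw $g_1,\dots,g_r$ independently from the conditional law of $g_0$ given $(x,Y,\gamma)$. For each value of $\gamma$ the point $\gamma x$ is uniform, so $g_0,\dots,g_r$ is the beginning of a $(\sigma,N)$-sample. The smallest flat $\Lambda_r$ containing these matrices is therefore independent of $\gamma$. Let $V$ be its direction. The first flat is $\Lambda=\Lambda_r\gamma$. It also has direction $V$, and it is the smallest flat containing $g_0\gamma,\dots,g_r\gamma$.

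Let $\Pi$ be the standard orthogonal projection onto $V^\perp$, and put $\Phi=\Pi g_0$. This rational matrix is independent of $\gamma$ and has rank $d-\dim V$. Moreover $\Pi\Lambda=\{\Phi\gamma\}$, so $\Lambda$ determines $\Phi\gamma$. By Corollary~\ref{frames},
\begin{equation}\label{ILambda}
I(\gamma;\Lambda)\ge L\Big(\frac hd\big(d-v_r(\sigma,N)\big)-\epsilon_L\Big).
\end{equation}

Next draw $g_0^*,\dots,g_s^*$ from the conditional law of $g_0\gamma$ given $(x,Y)$, conditionally independently of each other and of everything above. They form the beginning of a $(\sigma',N)$-sample. The second flat $\Lambda^*$ is the smallest one containing them, and $V^*$ denotes its direction. By \eqref{lipn} and conditional independence,
\begin{equation}\label{Istar}
F_{\sigma'}(N)-F_\sigma(N)=I(\gamma;x,Y)\ge I(\gamma;\Lambda^*).
\end{equation}

For each $i\le r$, the matrix $g_i\gamma$ can serve as the next term of the sample $g_0^*,\dots,g_s^*$. So \eqref{next} gives
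\[
\Prob(\Lambda\not\subset\Lambda^*)\le\frac{(r+1)d}{s+1}\le\frac{2d}M .
\]
Nested flats whose directions have the same dimension are equal. Hence
\[
1_{\Lambda\ne\Lambda^*}\le\dim V^*-\dim V+(d+1)1_{\Lambda\not\subset\Lambda^*},
\]
and
\begin{equation}\label{differ}
\Prob(\Lambda\ne\Lambda^*)\le v_s(\sigma',N)-v_r(\sigma,N)+2d(d+1)/M .
\end{equation}
Finally, $\gamma$ takes at most $e^{c_\mu L}$ values. Conditioning on whether $\Lambda=\Lambda^*$ gives
\[
H(\gamma\mid\Lambda^*)\le\log2+H(\gamma\mid\Lambda)+c_\mu L\,\Prob(\Lambda\ne\Lambda^*).
\]
Together with \eqref{ILambda}, \eqref{Istar} and \eqref{differ}, this proves the proposition.
\end{proof}

\section{Diophantine Approximation on the $d$-Torus}\label{approx}

We prove Theorem~\ref{thmB} first, and then apply it to suitable random walks on $\Gamma$.

\subsection{Cutoff}\hfill\par
Almost maximal entropy and a spectral gap imply mixing, as in Ozawa's proof of cutoff on Ramanujan graphs \cite{O}.

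\begin{proof}[Proof of Theorem~\ref{thmB}]
By the Shannon theorem for random walks \cite{KV}, $\mu^{*n}$ gives mass $1-o(1)$ to a set of $e^{hn+o(n)}$ matrices. They send $x$ into at most that many cubes. This proves (2).

For (1), choose $\eta>0$ with $h/(d(1+2\eta))>h/d-\epsilon$. Put $N=N(n)=\lfloor e^{hn/d}\rfloor$ and $m=\lfloor\eta n\rfloor$. For $a\in(\bbZ/N\bbZ)^d$ consider the probability density
\[
\rho_a(x)=N^d\mu^{*n}\setdef{g}{[gx]_N=a}
\]
on $\bbT^d$. Write $\E_a$ for the average over $a$. By Theorem~\ref{thmC},
\[
\E_a\int\rho_a\log\rho_a=d\log N-F_{\mu^{*n}}(N)=o(n).
\]
Let $\rho_a'$ equal $\rho_a$ where $\rho_a\le e^{c_0m/2}$, and $0$ elsewhere, with $c_0$ from Lemma~\ref{gap}. Since $t\log t\ge-1$, the last display implies $\E_a\|\rho_a-\rho'_a\|_1=o(1)$. By Lemma~\ref{gap}, $\|P^m\rho_a'-\int\rho_a'\|_2=O(e^{-c_0m/2})$. The function $P^m\rho_a$ is the analogue of $\rho_a$ for $\mu^{*(n+m)}$. So $\varphi_n(x):=\TV_N(n+m,x)$ satisfies
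\[
\int\varphi_n=\tfrac12\,\E_a\|P^m\rho_a-1\|_1=o(1).
\]

By convexity of total variation, $\TV_N(n+m+k,x)\le P^k\varphi_n(x)$. By Lemma~\ref{gap} again,
\[
\sum_n\ \sum_{k\ge\lfloor\eta n\rfloor}\Big\|P^k\varphi_n-\int\varphi_n\Big\|_2^2<\infty .
\]
Hence for a.e. $x$ we have $\TV_{N(n)}(n',x)\to0$ as $n\to\infty$, uniformly in $n'\ge(1+2\eta)n$.

For $N'\le N$, the cubes of side $1/N$ that are not contained in a cube of side $1/N'$ have total volume at most $dN'/N$. So $\TV_{N'}\le\TV_N+dN'/N$. Given $n'$, take $n=\lfloor n'/(1+2\eta)\rfloor$. By the choice of $\eta$, $N'/N(n)\to0$ uniformly in $N'\le e^{(h/d-\epsilon)n'}$. This proves (1).
\end{proof}

\subsection{Random walks of almost maximal entropy}\hfill\par
The next proposition is close to known results. See \cite{F} for hyperbolic groups, and Skenderi \cite{S} for free subsemigroups of almost full growth in Zariski dense groups. We give a direct proof in the generality we need.

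\begin{prop}\label{maxent}
Let $\Gamma$ be isotypic and $0<\delta<\delta_\Gamma$. Then there are $R>0$ and an isotypic probability measure $\mu$ on $B_R$ with $h(\mu)\ge\delta R$.
\end{prop}

\begin{proof}
We use the notation of \S\ref{reductive}, and fix $\eta>0$.

\emph{Step 1.} We find $f_1=1,f_2,\dots,f_m\in\Gamma\cap G^\circ$ and a compact subset $\Omega$ of the big cell with this property: for all $k_2\in\sK^\circ$ and $k\in\sK$, we have $k_2k^{-1}f_ik\in\Omega$ for at least $(1-\eta)m$ indices $i$.

Let $\chi$ be a polynomial whose zero set in $G^\circ$ is the complement of the big cell. The functions $f\mapsto\chi(k_2k^{-1}fk)$ on $G^\circ$ are nonzero. Together with the constants they span a space $\mathcal V$ of finite dimension $m_0$. The group $G^\circ$ is Zariski irreducible and $\Gamma\cap G^\circ$ is Zariski dense in it. So we can choose the $f_i$ one at a time, such that any $m_0$ or fewer of the evaluations at the $f_i$ are linearly independent on $\mathcal V$. Then a nonzero element of $\mathcal V$ vanishes at fewer than $m_0$ of the $f_i$.

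Take $m\ge\max(m_0,m_0/\eta)$. The $m_0$-th smallest of the numbers $|\chi(k_2k^{-1}f_ik)|$ is a positive continuous function of $(k_2,k)$, so it is bounded away from zero. This gives $\Omega$.

\emph{Step 2.} Let $R$ be large. Let $g$ be uniform in $B_R$, let $f$ be an independent uniform term of the list $f_1,\dots,f_m$, and let $\mu$ be the law of $\gamma=gf$. Implied constants in this step depend only on $\Gamma$ and $\eta$. We have $B_R\subset\supp\mu\subset B_{R+O(1)}$. For large $R$ the set $B_R$ has the same linear span as $\Gamma$, so $\mu$ is isotypic.

Let $G$ act on the compact space $G/\sA\sN\cong\sK$. Let $k$ be any random point of $\sK$ independent of $(g,f)$. Let $k'$ be its image under $\gamma$, that is, $\gamma k\in k'\sA\sN$. Write $gk=k_1ak_2$ with $k_1\in\sK$, $a\in\sA^+$ and $k_2\in\sK^\circ$. Then $\|\log a\|=O(R)$, and
\[
\gamma k=k_1az,\qquad z=k_2k^{-1}fk .
\]
With probability at least $1-\eta$ we have $z\in\Omega$. In that case $z=z_1b$ with bounded $z_1\in\bar\sN\sM$ and $b\in\sA\sN$. The element $az_1a^{-1}$ is bounded, so it equals $k_3b'$ with $k_3\in\sK$ and bounded $b'\in\sA\sN$. Thus
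\[
\gamma k=k_1k_3\,a\,(a^{-1}b'a)\,b ,
\]
and $a^{-1}b'a$ is bounded too. It follows that $k'=k_1k_3$, and that $\gamma\in k'a\Omega'$ for a compact set $\Omega'$ independent of $R$.

The set $k'\{a\in\sA:\|\log a\|=O(R)\}\Omega'$ is covered by $O(R^d)$ left translates of a fixed compact set. As $\Gamma$ is discrete, it contains $O(R^d)$ elements of $\Gamma$. Conditioning on whether $z\in\Omega$, we obtain
\[
H(\gamma\mid k')\le\eta\log\#B_R+O(\log R).
\]
Also $H(\gamma)\ge\log\#B_R$. So $J(\nu)\ge(1-\eta)\log\#B_R-O(\log R)$ for every probability measure $\nu$ on $G/\sA\sN$. By \eqref{chain}, $h(\mu)\ge\inf_\nu J(\nu)$. Now take $\eta$ small and $R$ large along a sequence realizing $\delta_\Gamma$, and replace $R$ by $R+O(1)$.
\end{proof}

\subsection{The exponent}\hfill\par
\begin{proof}[Proof of Theorem~\ref{thmA}]
If $\alpha>\delta_\Gamma/d$, then $\sum_{g\in\Gamma}\|g\|^{-d\alpha}<\infty$. By the Borel--Cantelli lemma, for every $x$ and a.e. $y$ there are finitely many solutions. Also a.e. $y$ lies outside $\Gamma x$. For such $y$ we have $\inf_g\|g\|^\alpha\|gx-y\|>0$. This proves the inequality $\ge$ in \eqref{uniform}.

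For the other inequality we may assume that $\delta_\Gamma>0$. Let $0<\alpha<\delta_\Gamma/d$. By Proposition~\ref{maxent} there are $R$ and an isotypic $\mu$ on $B_R$ with $h(\mu)/d>\alpha R$. Let $\mathcal E_n$ be the set of pairs $(x,y)$ such that $\|gx-y\|\le e^{-\alpha Rn}$ for some $g\in B_{Rn}$. By Theorem~\ref{thmB}(1), the measure of $\mathcal E_n$ tends to $1$.

Put $m=\lfloor\sqrt n\rfloor$. By Lemma~\ref{gap}, $(P\otimes P)^m$ has norm $O(e^{-c_0m})$ on $L^2_0(\bbT^d\times\bbT^d)$. So the set where $(P\otimes P)^m1_{\mathcal E_n}$ vanishes has measure $O(e^{-2c_0m})$, which is summable in $n$. Hence for a.e. $(x,y)$ and all large $n$, there are $\gamma,\gamma'\in\supp\mu^{*m}$ with $(\gamma x,\gamma'y)\in\mathcal E_n$. If $g\in B_{Rn}$ is a corresponding solution, then $g'=\gamma'^{-1}g\gamma$ satisfies
\[
\|g'\|\le e^{Rn+O(\sqrt n)},\qquad\|g'x-y\|\le e^{-\alpha Rn+O(\sqrt n)} .
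\]
Letting $\alpha$ increase to $\delta_\Gamma/d$ along a sequence proves \eqref{uniform}.

When $\delta_\Gamma>0$, the minimum in \eqref{uniform} is positive and tends to $0$, so infinitely many distinct minimizers occur. For $\alpha<\delta_\Gamma/d$, all but finitely many of them satisfy $\|gx-y\|<\|g\|^{-\alpha}$.
\end{proof}

\section{Sharpness}\label{sharp}

\subsection{The spectral barrier}\hfill\par
Let $\mu$ be supported on $B_R$. The mean ergodic argument of \cite{F,GGN} reaches targets of radius $r$ when the norm of $P$ on $L_0^2(\bbT^d)$ is small compared with $r^{d/2}$. But $P$ sends the character $e^{2\pi ix_1}$ to a convex combination of $O(e^{dR})$ characters, so $\|P\|\ge ce^{-dR/2}$. That argument therefore cannot give an exponent above $1$. For $\SL_d(\bbZ)$ the true exponent is $d-1$.

\subsection{Exceptional targets}\hfill\par
The group $\Gamma=\Sp_4(\bbZ)$ is strongly irreducible and has proximal elements. The ball of norm $T$ in $\Sp_4(\bbR)$ has volume of order $T^6$, so lattice point counting \cite{DRS,EM} gives $\delta_\Gamma=6$. The generic exponent is thus $3/2$. On the other hand, symplectic matrices satisfy $\|g^{-1}\|=\|g\|$. So $\|gx\|\ge\|x\|/\|g\|$ on the torus, and the exponent at the target $y=0$ is at most $1$ for every $x\ne0$. Theorem~\ref{thmA} therefore cannot be extended to all targets.

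\subsection{What remains open}\hfill\par
Some irreducibility assumption is necessary. A cyclic unipotent subgroup of $\SL_2(\bbZ)$ has $\delta_\Gamma=1$ and no dense orbit. We do not determine the exponent for groups that are not isotypic.

Our error terms come partly from compactness arguments and are not effective. In particular, we obtain nothing at the critical value $\alpha=\delta_\Gamma/d$. The proof also uses the randomness of $x$ in an essential way, and we do not know whether Theorem~\ref{thmB}(1) holds for every badly approximable starting point.

\end{document}
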